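\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\def\1{{\bf 1}}
\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\sB{{\mathcal B}}
\def\EE{{\mathcal E}}
\def\GG{{\mathcal G}}
\def\HH{{\mathcal H}}
\def\NN{{\mathcal N}}
\def\eps{\varepsilon}
\def\pf{\noindent{\bf Proof.} }
\def\qed{{\hfill $\Box$ \bigskip}}

\begin{document}
\title[Heat kernels under the parabolic Harnack inequality]{Sharp two-sided heat kernel and Green function estimates under the parabolic Harnack inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to constant factors and a linear change of time, the heat kernel of a general symmetric Markov process satisfying the parabolic Harnack inequality on a doubling space. The jump kernel may degenerate or vanish, and a diffusion part is allowed. The estimate is an explicit series over chains of jumps. It shows that two such heat kernels are comparable exactly when the jump kernels are. For pure jump processes, the estimate and a mean value condition on the jump kernel together characterize the Harnack inequality. We then add an arbitrary critical killing potential in a uniform domain, and obtain two-sided estimates of the heat kernel and the Green function up to the boundary, with no further assumption on the jump kernel.
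\end{abstract}
\maketitle

\section{Introduction and main results}

For diffusions on manifolds, the parabolic Harnack inequality is equivalent to two-sided heat kernel bounds of Aronson's type, see \cite{Ar, Gr, SC}, and \cite{BGK} for metric spaces. For jump processes, two-sided bounds are known when the jump kernel $J(x,y)$ is controlled from both sides by a function of the distance and of the volume of balls, see \cite{CK, CKK, BKKL, CKW21, Mu}. The parabolic Harnack inequality holds much more widely. It was characterized in \cite{BBK, CKW}, and it allows $J$ to vanish on large sets. By \cite{CKW}, it gives the usual stable-like estimates only if a matching lower bound on $J$ is added. Without such a bound, the size of the heat kernel has, to our knowledge, been found only for particular families.

The best understood family consists of kernels $\sB(x,y)|x-y|^{-d-\alpha}$ on a domain $D$, where $\sB$ decays at $\partial D$. Kim, Song and Vondra\v{c}ek \cite{KSV1, KSV2} began their systematic study. In \cite{KSV2} they found the Green function in the half-space, with critical killing, when $\sB$ is scale and translation invariant and comparable to a product of powers and logarithms. With Cho, they obtained the corresponding heat kernel \cite{CKSV1}, the Green function in $C^{1,1}$ sets \cite{CKSV2}, and the heat kernel in bounded Lipschitz sets without killing and in $C^{1,1}$ sets with killing \cite{CKSV3}. In these papers $\sB$ has a prescribed product form, and the heat kernel is produced by one or two large jumps. Here we prescribe no form for the jump kernel, and any number of jumps may be needed.

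Let $(M,d)$ be a metric space whose closed balls are compact, and let $\mu$ be a Radon measure with full support. We write $V(x,r)=\mu(B(x,r))$ and $dx=\mu(dx)$. Let $\phi$ be an increasing homeomorphism of $[0,\infty)$, and put $\rho=\phi^{-1}$. The next two assumptions are in force throughout.

\medskip\noindent
\textbf{(A1)} There are $C_0\ge1$ and $a_1,a_2>0$ such that, for $x\in M$ and $0<r\le R$,
$$
V(x,2r)\le C_0V(x,r),\qquad C_0^{-1}(R/r)^{a_1}\le \phi(R)/\phi(r)\le C_0(R/r)^{a_2}.
$$

\noindent
\textbf{(A2)} $X$ is the Hunt process of a regular Dirichlet form
$$
\EE(u,u)=\EE^{(c)}(u,u)+\frac12\iint (u(x)-u(y))^2J(x,y)\,dx\,dy
$$
on $L^2(M,\mu)$, with $\EE^{(c)}$ strongly local and $J\ge0$ symmetric. It is conservative, starts from every point, and has a jointly continuous transition density $p(t,x,y)$.

\medskip
A function $u(t,x)$ is \emph{caloric} in a cylinder if $u(t,x)=\E_xu(t-\sigma,X_\sigma)$ whenever $\sigma$ is the exit time of $s\mapsto(t-s,X_s)$ from a relatively compact open subset of the cylinder. The parabolic Harnack inequality reads as follows.

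\medskip\noindent
\textbf{(PHI)} There are $\eta\in(0,1/2]$ and $C_H\ge2$ with this property. If $x_0\in M$, $r>0$, $T=\phi(r)$, and $u\ge0$ is bounded on $\R\times M$ and caloric in $(0,4T)\times B(x_0,r)$, then
$$
u(s,x)\le C_Hu(t,y),\qquad s\in(T,2T),\quad t\in(3T,4T),\quad x,y\in B(x_0,\eta r).
$$

\medskip
We say that \textbf{(UJS)} holds if there is $C>0$ such that, for every $r>0$,
$$
J(x,y)\le \frac{C}{V(x,r)}\int_{B(x,r)}J(z,y)\,dz\qquad\text{for a.e. $x,y$ with } d(x,y)\ge2r .
$$
This condition comes from \cite{BBK}, and it is a consequence of \textbf{(PHI)}. Define
$$
k_t(x,y):=\frac{\1_{\{d(x,y)<\rho(t)\}}}{V(x,\rho(t))}+tJ(x,y)\1_{\{d(x,y)\ge\rho(t)\}} .
$$
Let $k_t^{(1)}=k_t$ and $k_t^{(n+1)}(x,y)=\int k_t(x,z)k_t^{(n)}(z,y)\,dz$, and set
$$
q_\theta(t,x,y):=\sum_{n=1}^\infty\theta^n\,k^{(n)}_{t/n}(x,y).
$$
This function depends only on $J$, $\phi$ and the metric measure space. Our main result is the following.

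\begin{thm}\label{t:main}
Assume \textbf{(PHI)}. There is $\theta_0>0$ such that for each $\theta\in(0,\theta_0]$ there are $C_1,C_2\ge1$ with
$$
q_\theta(t,x,y)\le p(t,x,y)\le C_1\,q_\theta(C_2t,x,y)
$$
for all $t>0$ and a.e. $x,y\in M$. Here $\theta_0$ depends only on the constants in \textbf{(A1)} and \textbf{(PHI)}, and $C_1,C_2$ depend in addition on $\theta$.
\end{thm}

We write $F\approx F'$ if $c_1F'(c_2t,x,y)\le F(t,x,y)\le c_3F'(c_4t,x,y)$ for some positive constants. So $p\approx q_\theta$. The change of time cannot be avoided, as Brownian motion shows. It is the only loss. If $p(2t,\cdot,\cdot)\le Cp(t,\cdot,\cdot)$, then $p\asymp q_\theta$. In every case, $F\approx F'$ implies that $\int_0^\infty F\,dt\asymp\int_0^\infty F'\,dt$.

\begin{thm}\label{t:cons}
(a) Let $X$ and $X'$ be processes on $(M,d,\mu)$ satisfying \textbf{(PHI)} with the same $\phi$. There are constants with $p(t,x,y)\le Cp'(C't,x,y)$ for all $t,x,y$ if and only if $J\le C''J'$ a.e. for some $C''$. In particular, $p\approx p'$ if and only if $J\asymp J'$.

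(b) Assume \textbf{(PHI)}, let $N\ge1$, and put $k_t^{[N]}=\sum_{n\le N}k_t^{(n)}$. Then $p(t,\cdot,\cdot)\asymp k_t^{[N]}$ a.e., uniformly in $t>0$, if and only if $k_{2t}^{[N+1]}\le Ck_t^{[N]}$ a.e. for some $C$ and all $t>0$.

(c) Suppose that $\EE^{(c)}=0$ and that $V(x,R)\ge c(R/r)^aV(x,r)$ for some $a,c>0$ and all $x$ and $r\le R$. Then \textbf{(PHI)} holds for a constant multiple of $\phi$ if and only if \textbf{(UJS)} holds and $p\approx q_\theta$ for all small $\theta$.
\end{thm}

Part (c) supplies the heat kernel side of the Grigor'yan--Saloff-Coste equivalence for non-local forms. Part (b) decides when $N$ jumps suffice. For L\'evy processes, small times and one jump, a convolution criterion of this kind is due to Kaleta and Sztonyk \cite{KS}.

We now introduce a boundary and killing. The process $X$ plays the role of the reflected process on $M=\overline D$.

\medskip\noindent
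\textbf{(A3)} $M$ is unbounded, $D\subsetneq M$ is open and dense, and $\delta(x):=d(x,M\setminus D)$. There is $C_U\ge1$ such that any $x,y\in D$ are joined by a curve in $D$ of diameter at most $C_Ud(x,y)$ on which $\delta(z)\ge C_U^{-1}(d(x,z)\wedge d(z,y))$. The function $\kappa$ is Borel on $D$, and $0\le\kappa\le C_U/\phi(\delta)$.

\medskip
Let $Y$ be $X$ killed at rate $\kappa$ and upon leaving $D$. Denote its lifetime by $\zeta$, its transition density by $p^\kappa$, and its Green function by $G=\int_0^\infty p^\kappa\,dt\in[0,\infty]$. Let $\omega^x_r$ be the law of $Y$ on leaving $B(x,r)$. It is a sub-probability measure on $D$. Set
$$
\Pi(t,x,y):=\iint p(t,z,z')\,\omega^x_{\rho(t)}(dz)\,\omega^y_{\rho(t)}(dz').
$$

\begin{thm}\label{t:killed}
Assume \textbf{(PHI)} and \textbf{(A3)}. Then, for $t>0$ and $x,y\in D$,
$$
p^\kappa(t,x,y)\approx\Pi(t,x,y),\qquad G(x,y)\asymp\int_0^\infty\Pi(t,x,y)\,dt,
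$$
and $\P_x(\zeta>t)\asymp\P_x(\zeta>2t)\asymp\omega^x_{\rho(t)}(D)$.
\end{thm}

Thus the killing, however large its constant, is felt only within distance $\rho(t)$ of the two endpoints. Under one more condition on $J$, only the total masses of the exit laws matter. Put $b_r(x):=\phi(r)\int_{B(x,r)^c}J(x,z)\,dz$.

\medskip\noindent
\textbf{(F)} There are $N\ge0$ and $C>0$ such that, for every $r>0$ and a.e. $x,y$ with $d(x,y)\ge2r$,
$$
\Big(1\wedge\frac{\delta(y)}r\Big)^NJ(x,y)\le \frac{C\,b_r(x)}{V(x,r)}\int_{B(x,r)}J(z,y)\,dz.
$$

\begin{thm}\label{t:factor}
Assume \textbf{(PHI)}, \textbf{(A3)} and \textbf{(F)}. Then
$$
p^\kappa(t,x,y)\approx\P_x(\zeta>t)\,\P_y(\zeta>t)\,p(t,x,y).
$$
Consequently, for $\theta\le\theta_0$ and a.e. $x,y\in D$,
$$
G(x,y)\asymp\int_0^\infty\P_x(\zeta>t)\,\P_y(\zeta>t)\,q_\theta(t,x,y)\,dt .
$$
\end{thm}

The boundary factors cannot be expressed through the order of magnitude of $J$ and $\kappa$ alone. Already in \cite{KSV2}, the decay exponent changes when $\kappa$ is multiplied by a constant.

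The next result places the degenerate forms in this framework.

\begin{prop}\label{p:euclid}
Let $D\subsetneq\R^d$ be an unbounded uniform domain, $M=\overline D$, $\mu$ the Lebesgue measure on $D$, and $0<\alpha<2$. Let $J(x,y)=\sB(x,y)|x-y|^{-d-\alpha}$, where $\sB\ge0$ is symmetric, Borel and bounded, and $\sB(x,y)\ge c$ when $|x-y|\le c\,\delta(x)$, for some $c>0$. Let $X$ correspond to the closure of the pure jump form on ${\rm Lip}_c(\overline D)$.

(a) If \textbf{(UJS)} holds, then \textbf{(A1)}, \textbf{(A2)} and \textbf{(PHI)} hold with $\phi(r)$ a constant multiple of $r^\alpha$.

(b) Conditions \textbf{(UJS)} and \textbf{(F)} hold if $\sB(x,y)\asymp\Phi\big(1\wedge\frac{\delta(x)}{|x-y|},1\wedge\frac{\delta(y)}{|x-y|}\big)$, where
$$
\Phi(u,v)=(u\wedge v)^{\beta_1}(u\vee v)^{\beta_2}\log^{\beta_3}\Big(1+\frac{u\vee v}{u\wedge v}\Big)\log^{\beta_4}\Big(1+\frac1{u\vee v}\Big),
$$
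all $\beta_i\ge0$, $\beta_1>0$ if $\beta_3>0$, and $\beta_2>0$ if $\beta_4>0$.
\end{prop}

Part (b) is the class of \cite{KSV2} without its continuity, invariance and dimension assumptions. In the setting of that paper, the time integral in Theorem \ref{t:factor} has the three forms of \cite[Theorem 1.1]{KSV2}, as computed in \cite{CKSV1}. Part (a) contains kernels of a quite different kind. In Section \ref{s:ex} we give one whose heat kernel decays like $\exp(-c\log^2|x-y|)$, so that no finite number of jumps suffices. We also show that the two-jump formula of \cite{CKSV3} can fail without the restriction on indices imposed there, as its authors expected, and that an upper bound on $J$ and coercivity cannot replace \textbf{(PHI)} in Theorem \ref{t:cons}(a). Kernels that blow up at the boundary, as in \cite{CKSV4}, are not treated here.

\medskip
We now describe the proofs. Section \ref{s:phi} derives from \textbf{(PHI)} all the estimates that we need, including $k_t\le Cp(t,\cdot,\cdot)$. Chaining this bound gives the lower bound in Theorem \ref{t:main}.

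Section \ref{s:main} shows that chaining is always sharp. Cutting a path at its successive exits from balls is a classical device, see \cite{BB}. We use it with two new ingredients. First, the discounted exit kernel is dominated pointwise by a small multiple of a power of $k_s$. Second, the radius of the balls is chosen path by path, so that the number of exits matches the time available.

Section \ref{s:int} proves that the killing does not affect the heat kernel away from the boundary. The reason is that \textbf{(UJS)} improves itself to a mean value inequality with a weight vanishing to any order at the boundary, so every chain can be moved inside. Section \ref{s:bdry} treats the two ends of the path by a variant of the box method of \cite{BaBu}, and proves Theorems \ref{t:killed} and \ref{t:factor}. It uses no boundary Harnack principle, which can fail here by \cite{KSV2}.

\medskip
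\textbf{Notation:} The letter $c$ denotes a positive constant that may change from line to line. It depends only on the constants in the assumptions and on the parameters of the statement being proved. We write $F\asymp F'$ if $c^{-1}F'\le F\le cF'$, and $s\sim_Lr$ if $L^{-1}\le s/\phi(r)\le L$. Test functions $f,g$ are non-negative and vanish at the cemetery. For open $B$, $\tau_B:=\inf\{t\ge0:X_t\notin B\}$. The semigroups of $X$ and $Y$ are $P_t$ and $Q_t$, and a superscript $B$ indicates killing at $\tau_B$. We choose their densities to be symmetric and to satisfy the Chapman--Kolmogorov equation everywhere.

Kernels are identified with integral operators, and functions with multiplication operators. Inequalities between kernels hold a.e. unless we say otherwise. We put
$$
A_r(x,y):=\frac{\1_{\{d(x,y)<r\}}}{V(x,r)},\qquad J_r:=J\1_{\{d\ge r\}},\qquad K_r:=A_r+\phi(r)J_r,
$$
so that $k_t=K_{\rho(t)}$. By doubling, $A_r(x,y)\asymp A_r(y,x)$, $A_r^2\le cA_{2r}$, and $A_R\le cA_rA_{R+r}$ for $r\le R$, at all points.

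\section{Consequences of the parabolic Harnack inequality}\label{s:phi}

In this section we assume \textbf{(PHI)}. Most of its results are known for pure jump processes, see \cite{BBK, CKW}. We give proofs because we allow a local part and do not assume reverse doubling. We often use the L\'evy system formula: for a stopping time $\sigma$ and $F\ge0$ vanishing on the diagonal,
$$
\E_x\sum_{u\le\sigma}F(X_{u-},X_u)=\E_x\int_0^\sigma\!\!\int F(X_u,z)J(X_u,z)\,dz\,du .
$$
It holds for $Y$ as well. Since $X_u$ has a density, a.e. inequalities for $J$ may be used on the right side.

Apply \textbf{(PHI)} to $P_uf(x)$ on the time interval $(t-3T/2,t+5T/2)$ with $T=(t'-t)/2$. We get, for $t\le t'\le2t$ and $z\in B(x,\eta\rho(t/2))$,
\begin{equation}\label{e:mono}
P_tf(x)\le C_HP_{t'}f(x),\qquad P_tf(x)\le C_HP_{2t}f(z).
\end{equation}
Averaging over $z$ gives
\begin{equation}\label{e:due}
p(t,x,y)\le c/V(x,\rho(t)).
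\end{equation}
The caloric function in the next proof is the one used in \cite{BBK} to derive \textbf{(UJS)}.

\begin{lemma}\label{l:exit}
Let $\tau=\tau_{B(x_0,r)}$, $T=\phi(r)$ and $x,y\in B(x_0,\eta r)$. For $a\ge0$ and $0<h\le T/2$,
\begin{equation}\label{e:exit}
\E_x[g(X_\tau);a<\tau\le a+h]\le \frac{C_Hh}{T}\,\E_y[g(X_\tau);\tau\le a+3T].
\end{equation}
Consequently, for all $h>0$,
\begin{equation}\label{e:tail}
\P_x(\tau\le h)\le C_Hh/\phi(r).
\end{equation}
\end{lemma}

\pf We may assume that $g$ is bounded. By the strong Markov property, $u(t,z)=\E_z[g(X_\tau);t-h<\tau\le t]$ is caloric in $\R\times B(x_0,r)$. Hence $u(a+h,x)\le C_Hu(t,y)$ when $3T/2<t-a-h<5T/2$. Integrating over these $t$ gives \eqref{e:exit}. For \eqref{e:tail}, take $g=1$ and $a=0$; the case $h>T/2$ is trivial. \qed

\begin{lemma}\label{l:ndl}
For $L\ge4$ there is $c>0$ such that, if $4\phi(R)\le v\le L\phi(R)$, $x\in B(x_0,\eta^2R)$, and $f$ vanishes outside $B(x_0,\eta^2R)$, then
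$$
P_v^{B(x_0,R)}f(x)\ge c\,\|f\|_1/V(x_0,R).
$$
\end{lemma}

\pf Let $f$ be bounded, $B=B(x_0,\eta R)$, $h=\phi(\eta R)/(2C_H)$ and $u(t,\cdot)=P_t^{B(x_0,R)}f$. By symmetry and \eqref{e:tail}, $\int_BP^B_hf=\int fP_h^B1\ge\|f\|_1/2$. So $u(h,z)\ge\|f\|_1/(2\mu(B))$ for some $z\in B$. Since $B(z,\rho(h))\subset B(x_0,R)$, the proof of \eqref{e:mono} gives $u(t,z)\le C_Hu(t',z)$ for $h\le t\le t'\le t+h$. A bounded number of such steps yields $u(h,z)\le cu(v-2\phi(R),z)$. Finally, $u(v-2\phi(R),z)\le C_Hu(v,x)$ by \textbf{(PHI)} in $B(x_0,R)$. \qed

To shorten times, we use a quantitative form of a standard analyticity argument.

\begin{lemma}\label{l:an}
For $L\ge1$ there is $c>0$ with the following property. Let $(T_u)$ be a symmetric sub-Markov semigroup, let $f,g\ge0$ be in $L^2$, and let $s>0$. If $\langle T_uf,g\rangle\ge L^{-1}\|f\|_2\|g\|_2$ for some $u\in[s/L,Ls]$, then $\langle T_uf,g\rangle\ge c\|f\|_2\|g\|_2$ for some $u\in[s/4,s/2]$.
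\end{lemma}

\pf By the spectral theorem, $u\mapsto\langle T_{su}f,g\rangle/(\|f\|_2\|g\|_2)$ is holomorphic and bounded by $1$ in the right half-plane. If no $c$ existed, Montel's theorem would give a holomorphic limit of such functions that vanishes on $[1/4,1/2]$ but not on all of $[1/L,L]$. This is impossible. \qed

\begin{prop}\label{p:basic}
Condition \textbf{(UJS)} holds, and therefore
\begin{equation}\label{e:ujs}
J_{2r}\le cA_rJ_r,\qquad J_{2r}\le cJ_rA_r .
\end{equation}
Moreover, for $L\ge1$ there is $C>0$ such that, whenever $s\sim_Lr$:

(i) $K_r\le CP_s$, and $A_r(x,y)\le Cp(s,x,y)$ for all $x,y$;

(ii) $P_sf(x)\le CP_{3s}f(x')$ if $d(x,x')\le Lr$;

(iii) $K_r\le CK_R$ if $r\le R\le Lr$.
\end{prop}

\pf Let $d(x,y)<r$. Define $\ell$ by $16\phi(\ell)=s$, and let $f,g$ be the indicators of $B(x,\eta^2\ell)$ and $B(y,\eta^2\ell)$. Lemma \ref{l:ndl} with $x_0=x$ and $\eta^2R=r+\ell$ gives $\langle P_{4\phi(R)}f,g\rangle\ge cV(x,r)$. By Lemma \ref{l:an}, $\langle P_uf,g\rangle\ge cV(x,r)$ for some $u\in[s/4,s/2]$. Write $P_s=P_vP_uP_v$, where $v\in[4\phi(\ell),6\phi(\ell)]$, and use Lemma \ref{l:ndl} in $B(x,\ell)$ and $B(y,\ell)$. This gives $p(s,x,y)\ge c/V(x,r)$, the second claim of (i). Using it with a larger $L$, and \eqref{e:mono}, we obtain (ii):
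$$
P_{3s}f(x')\ge\int_{B(x,\eta\rho(s/2))}p(s,x',z)P_{2s}f(z)\,dz\ge cP_sf(x).
$$

Next let $B=B(x_0,r)$, $\tau=\tau_B$, $T=\phi(r)$, and let $g$ vanish on $B(x_0,2r)$. For $a=0$, the left side of \eqref{e:exit} equals $\int_0^hP_u^B(Jg)(x)\,du$. Replace $Jg$ by $Jg\wedge n$, divide by $h$, let $h\to0$ in $L^2(B)$, and let $n\to\infty$. For a.e. $x\in B(x_0,\eta r)$ and all $y\in B(x_0,\eta r)$, we get
\begin{equation}\label{e:Jg}
T\,Jg(x)\le C_H\E_y[g(X_\tau);\tau\le3T]=C_H\int_0^{3T}P^B_u(Jg)(y)\,du .
\end{equation}
Averaging over $y$ gives $Jg(x)\le c\mu(B)^{-1}\int_BJg$. Use this with $r/2$ in place of $r$, and with $x_0$ in a countable dense set. This proves \textbf{(UJS)}, and \eqref{e:ujs} follows by symmetry.

Now take $y=x$ and $g=\1_{B(x_0,2r)^c}P_{3T}f$ in \eqref{e:Jg}. On $\{\tau\le3T\}$ we have $g\le C_HP_{6T-\tau}f$. The strong Markov property gives $T\,Jg(x)\le cP_{6T}f(x)$. Thus $TJ_{3r}P_{3T}\le cP_{6T}$, and
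$$
TJ_{6r}\le cTJ_{3r}A_{3r}\le cTJ_{3r}P_{3T}\le cP_{6T}.
$$
Replace $r$ here by $(r/6)\wedge\rho(s/6)$ and use \eqref{e:mono}. We obtain $\phi(r)J_r\le cP_s$, which completes (i). By (i) and \eqref{e:due}, $K_r(x,y)\le c/V(x,r)$. This gives (iii) on $\{d<R\}$, and (iii) is obvious on $\{d\ge R\}$. \qed

\section{Proof of Theorems \ref{t:main} and \ref{t:cons}}\label{s:main}

\subsection{Lower bound}
By Proposition \ref{p:basic}(i), there is $c_0$ with $k_s\le c_0P_s$ for all $s$. Hence $k_{t/n}^{(n)}\le c_0^nP_t$, and $q_\theta\le p$ for $\theta\le\theta_0:=1/(2c_0)$.

\subsection{Upper bound}
Let $r>0$, $\Lambda\ge2$, $T=\phi(r)$ and $\lambda=\Lambda/T$. With $\tau=\tau_{B(x,r)}$, define
$$
\HH g(x):=\E_x[e^{-\lambda\tau}g(X_\tau)],\qquad \GG f(x):=\E_x\int_0^\tau e^{-\lambda u}f(X_u)\,du .
$$

\begin{lemma}\label{l:step}
There is $C_3$, independent of $r$ and $\Lambda$, such that $\HH1\le C_3/\Lambda$ and
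$$
\HH^n\GG f(x)\le T\,(C_3/\Lambda)^n\,A_rK_{6r}^{2n}f(x)\qquad\text{for all }x\in M,\ n\ge1 .
$$
\end{lemma}

\pf Use \eqref{e:exit} with $h=1/\lambda\le T/2$ and $a=ih$, $i\ge0$. For $y\in B(x,\eta r)$,
$$
\HH g(x)\le\frac{C_H}\Lambda\sum_{i\ge0}e^{-i}\,\E_y[g(X_\tau);\tau\le ih+3T]
\le\frac{C_H}\Lambda\sum_{i\ge0}e^{3-i/2}\,\E_y[e^{-\tau/T}g(X_\tau)],
$$
where $\tau$ is still the exit time from $B(x,r)$. Therefore
\begin{equation}\label{e:H}
\HH g(x)\le\frac{c}{\Lambda V(x,r)}\int_{B(x,r)}\E_y[e^{-\tau/T}g(X_\tau)]\,dy .
\end{equation}
In particular $\HH1\le c/\Lambda$. Let $U=\int_0^\infty e^{-u/T}P_u\,du$, so that $\|Uf\|_1\le T\|f\|_1$.

Split $g=g_1+g_2$, where $g_1=g\1_{B(x,3r)}$. By the L\'evy system formula,
$$
\E_y[e^{-\tau/T}g_2(X_\tau)]\le U(\1_{B(x,r)}J_{2r}g)(y).
$$
So \eqref{e:H} gives $\HH g_2(x)\le c\Lambda^{-1}TA_rJ_{2r}g(x)$.

If $g=A_rf$, then $g_1\le cA_{4r}f(x)$ everywhere. Hence
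$$
\HH A_rf(x)\le c\Lambda^{-1}\big(A_{4r}+TA_rJ_{2r}A_r\big)f(x).
$$
If $g=\GG f$, then $g_1\le Uf'$ with $f'=f\1_{B(x,4r)}$. Since $\E_y[e^{-\tau/T}Uf'(X_\tau)]\le Uf'(y)$, we get $\HH g_1(x)\le c\Lambda^{-1}TA_{4r}f(x)$ from \eqref{e:H}. Also $\GG f\le U(f\1_{B(z,2r)})$ on $B(z,r)$, so $A_r\GG\le cTA_{2r}$. By \eqref{e:ujs}, $J_{2r}\GG\le cTJ_rA_{2r}$. Hence
$$
\HH\GG f(x)\le c\Lambda^{-1}T\big(A_{4r}+TA_rJ_rA_{2r}\big)f(x).
$$
Now use $A_{4r}\le cA_rA_rA_{6r}$ and Proposition \ref{p:basic}(iii). We obtain
$$
\HH A_rf\le c\Lambda^{-1}A_rK_{6r}^2f,\qquad \HH\GG f\le c\Lambda^{-1}TA_rK_{6r}^2f .
$$
These hold at every point, because a.e. inequalities were used only to the right of a factor $A_r$. The lemma follows by induction. \qed

\noindent{\bf Proof of the upper bound in Theorem \ref{t:main}.}
Fix $t>0$ and $x\in M$. The number $\Lambda$ will be chosen at the end, and constants do not depend on it unless indicated. For $j\ge0$ let
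$$
r_j=2^{-j}\rho(\Lambda t),\qquad m_j=\Lambda t/\phi(r_j).
$$
Then $m_0=1$, $\sum_jm_j^{-1}\le c$, and $m_{j+1}\le c_1m_j$ for some $c_1>1$. Let $\HH_j,\GG_j$ be the above operators for $r=r_j$. Their discount rate is $m_j/t$. Define
$$
\tau^j_0=0,\qquad \tau^j_{n+1}=\inf\{u\ge\tau^j_n: d(X_u,X_{\tau^j_n})\ge r_j\},\qquad \NN_j(u)=\max\{n:\tau^j_n\le u\}.
$$

We claim that $\NN_j(u)\le\NN_{j+1}(u)$. Suppose that $(\tau^j_n,\tau^j_{n+1}]$ is bounded and contains no $\tau_l^{j+1}$. Then $X_{\tau^j_n}$ and $X_{\tau^j_{n+1}}$ lie in one open ball of radius $r_j/2$. But their distance is at least $r_j$. This proves the claim.

If $\Lambda>e^2C_3$, then the bound $\HH_j1\le C_3/\Lambda$ gives
$$
\P_x(\NN_j(2t)>m_j)\le e^{2m_j}(C_3/\Lambda)^{m_j}\longrightarrow0\qquad(j\to\infty).
$$
So, almost surely, for each $u\le2t$ there is a least $j$ with $\NN_j(u)\le m_j$. If $j\ge1$, then
$$
\NN_j(u)\ge\NN_{j-1}(u)>m_{j-1}\ge m_j/c_1 .
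$$
Thus either $\NN_0(u)=0$, or $m_j/c_1<\NN_j(u)\le m_j$ for some $j\ge0$.

If $\NN_0(u)=0$, then $X_u\in B(x,r_0)$. By the strong Markov property,
$$
\E_x\int_0^{2t}f(X_u)\1_{\{\NN_j(u)=n\}}\,du\le e^{2m_j}\HH_j^n\GG_jf(x).
$$
Together with \eqref{e:mono} and \eqref{e:due}, this yields
\begin{equation}\label{e:sum}
\begin{split}
\frac{t}{C_H}P_tf(x)&\le\E_x\int_t^{2t}f(X_u)\,du\\
&\le c(\Lambda)\,tA_{r_0}f(x)+\sum_{j\ge0}\ \sum_{m_j/c_1<n\le m_j}e^{2c_1n}\,\HH_j^n\GG_jf(x).
\end{split}
\end{equation}
For the pairs $(j,n)$ in this sum, $\phi(r_j)=\Lambda t/m_j\asymp\Lambda t/(2n+1)$. So there is $b\ge1$, independent of $\Lambda$, such that
$$
6r_j\le\rho\big(b\Lambda t/(2n+1)\big)\le cr_j .
$$
By Lemma \ref{l:step} and Proposition \ref{p:basic}(iii),
$$
e^{2c_1n}\,\HH_j^n\GG_j\le\frac{\Lambda t}{m_j}\Big(\frac{c_2}\Lambda\Big)^nk^{(2n+1)}_{b\Lambda t/(2n+1)} .
$$
Choose $\Lambda>e^2C_3$ so large that $c_2/\Lambda\le\theta^3$. Then $(c_2/\Lambda)^n\le\theta^{2n+1}$. Since $\sum_jm_j^{-1}\le c$ and $A_{r_0}\le ck_{b\Lambda t}$, the right side of \eqref{e:sum} is at most $c(\theta)\,t\int q_\theta(b\Lambda t,x,y)f(y)\,dy$. This proves the theorem with $C_2=b\Lambda$. \qed

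\subsection{Proof of Theorem \ref{t:cons}}
(a) If $J\le aJ'$ with $a\ge1$, then $q_{\theta/a}\le q'_\theta$, and Theorem \ref{t:main} applies. The converse holds because $t^{-1}p(t,x,y)\,dx\,dy\to J(x,y)\,dx\,dy$ vaguely off the diagonal as $t\to0$.

(b) Proposition \ref{p:basic}(i), with $s=t/n$ for $n\le N+1$, gives $k_t^{[N]}+k_{2t}^{[N+1]}\le cP_t$. This proves necessity and the lower bound. Suppose that $k_{2t}^{[N+1]}\le Ck_t^{[N]}$. By Proposition \ref{p:basic}(iii), $k_s^{[N]}\asymp k_{s'}^{[N]}$ for $s\le s'\le2s$, and $k_sk_s^{[N]}\le ck_s^{[N]}$. It follows that $k_{t/n}^{(n)}\le c^nk_{t/n}^{[N]}\le c_1^nk_t^{[N]}$. Apply Theorem \ref{t:main} with $\theta<1/c_1$.

(c) Multiplying $\phi$ by a constant changes $k_t$ only by a bounded factor and a linear change of time. So necessity follows from Theorem \ref{t:main} and Proposition \ref{p:basic}.

Conversely, the lower bound on $p$ gives $K_r\le cP_{c'\phi(r)}$. Hence the integrals of $K_r$ in either variable are bounded. By \textbf{(UJS)}, $J(x,y)\le c/(V(x,R)\phi(R))$ with $R=d(x,y)$. Thus $K_r(x,y)\le c/V(x,d(x,y))$ for all $r$. In a chain $x=z_0,\dots,z_n=y$, let $(z_{i-1},z_i)$ be a longest step, of length $\ell$. Then $B(x,R)\subset B(z_{i-1},2n\ell)$, so $K_r(z_{i-1},z_i)\le cn^c/V(x,R)$. Integrating the other factors and summing over $i$, we get
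\begin{equation}\label{e:Kn}
K_r^n(x,y)\le c^n/V(x,d(x,y)).
\end{equation}
Taking $\theta$ small and using continuity, we conclude that $p(t,x,y)\le c/V(y,d(x,y))$ for all $t$ and $x\ne y$.

Let $B=B(x_0,r)$, $t\le\phi(\eps r)$ and $x,y\in B(x_0,\eps\rho(t))$. If $\eps$ is small, reverse doubling gives
\begin{align*}
p^B(t,x,y)&=p(t,x,y)-\E_x[p(t-\tau_B,X_{\tau_B},y);\tau_B<t]\\
&\ge\frac{c_2}{V(x_0,\rho(t))}-\frac{c_3}{V(x_0,r)}\ge\frac{c_2}{2V(x_0,\rho(t))}.
\end{align*}
This is condition NDL$(\phi)$ of \cite{CKW}. By \cite[Theorem 1.20]{CKW}, for pure jump forms on spaces with doubling and reverse doubling, NDL$(\phi)$ and \textbf{(UJS)} imply PHI$^+(\phi)$. The latter is \textbf{(PHI)} for a constant multiple of $\phi$, stated with essential suprema and infima. It implies the pointwise form, because $X_s$ has a density and a bounded caloric function satisfies $u(t,x)=\E_xu(t-s,X_s)+o(1)$ as $s\to0$. \qed

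\section{Interior estimates for the killed process}\label{s:int}

In this section and the next we assume \textbf{(PHI)} and \textbf{(A3)}. Our goal here is Proposition \ref{p:int}. Put
$$
D_r:=\{\delta>r\},\qquad w_r:=1\wedge\frac\delta r,\qquad W(x,r):=B(x,r)\cap D_{\eps_0r},
$$
where $\eps_0=1/(8C_U)$. Since $M$ is connected and unbounded, no sphere in $M$ is empty. The following geometric facts are standard.

\begin{lemma}\label{l:geo}
(a) $\mu(W(x,r))\ge cV(x,r)$ for all $x\in M$ and $r>0$.

(b) $\mu(B(x,r)\setminus D_{\eps r})\le cV(x,r)/\log(1/\eps)$ for $\eps\le1/2$. In particular, $\mu(M\setminus D)=0$.

(c) For $L\ge1$ there is $L_1$ such that, for every $a>0$, any $x,y\in D_{r/L}$ with $d(x,y)\le Lr$ are joined by points $x=z_0,\dots,z_m=y$ of $D_{r/L_1}\cap B(x,L_1r)$ with $d(z_{i-1},z_i)<ar$ and $1\le m\le c(L,a)$.
\end{lemma}

\pf (a) Join a point $x'\in D\cap B(x,r/8)$ to a distant point by a curve as in \textbf{(A3)}. Take $z$ on it with $d(x',z)=r/4$. Then $B(z,\eps_0r)\subset W(x,r)$.

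(b) Let $E=B(x,r)\setminus D_{\eps r}$. For $\eps r\le\ell\le r$, let $S_\ell=B(x,2r)\cap\{\eps_0\ell<\delta<2\ell\}$. If $z\in E$, then $W(z,\ell)\subset S_\ell$. So $\1_E\le cA_\ell\1_{S_\ell}$, and $\mu(E)\le c\mu(S_\ell)$. At least $c\log(1/\eps)$ of the sets $S_\ell$ are disjoint.

(c) The curve in \textbf{(A3)} lies in $D_{r/L_1}\cap B(x,L_1r)$ for a suitable $L_1$. By doubling, it is covered by boundedly many balls of radius $ar/2$ centered on it. Its connectedness provides the chain. \qed

The next proof uses an iteration familiar from the theory of subharmonic functions, cf.~\cite{Do}.

\begin{lemma}\label{l:weight}
For every $N\ge0$ there is $C>0$ such that, for all $r>0$,
$$
J_{2r}\le CA_rw_r^NJ_r,\qquad J_{2r}\le CJ_rw_r^NA_r,\qquad J_{3r}\le CA_rw_r^NJ_rw_r^NA_r .
$$
\end{lemma}

\pf Let $r_i=2^{-i}r$ for $i\ge1$. For a.e. $y$, the function $J(\cdot,y)$ is essentially bounded off $B(y,r)$, by Proposition \ref{p:basic}(i) and \eqref{e:due}. It also satisfies \textbf{(UJS)} a.e. there, for all the radii $r_i$. Fix such a $y$, let $d(x,y)\ge2r$, and put
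$$
I=A_r\big(w_r^NJ(\cdot,y)\big)(x),\qquad M_i=\mathop{\rm ess\,sup}_{B(x,r-r_i)}J(\cdot,y).
$$
For $z\in B(x,r-r_i)$, apply \textbf{(UJS)} in $B(z,r_{i+1})\subset B(x,r-r_{i+1})$. On $D_{\eps r_{i+1}}$ we have $w_r\ge\eps2^{-i-1}$. On the rest of the ball we use Lemma \ref{l:geo}(b). This gives
$$
M_i\le c(\eps)\,b^iI+\frac{c_1}{\log(1/\eps)}M_{i+1},
$$
where $b>1$ and $c_1$ do not depend on $\eps$. Choose $\eps$ so that the last coefficient is at most $1/(2b)$. As $(M_i)$ is bounded, iteration yields $M_1\le cI$. This proves the first inequality. The second follows by symmetry. For the third, apply the bound $J(x,y)\le cI$ in each variable in turn. \qed

\begin{lemma}\label{l:crude}
For $L\ge1$ there are $c,\nu>0$ and $L_2\ge2$ such that, if $s\sim_Lr$, $x,y\in D$ and $d(x,y)\le Lr$, then
$$
p^{\kappa,B(x,L_2r)}(s,x,y)\ge c\,w_r(x)^\nu w_r(y)^\nu/V(x,r).
$$
\end{lemma}

\pf First let $x,y\in D_{r/L}$. Take $L_1$ from Lemma \ref{l:geo}(c), and put $\ell=(r/(2L_1))\wedge\rho(s/16)$ and $B=B(x,2L_1r)$. Join $x$ to $y$ by a chain $z_0,\dots,z_m$ with steps shorter than $\eta^2\ell/2$. On $B(z_i,\ell)$ we have $\delta\ge\ell$, and so $\kappa\le c/\phi(\ell)$. Hence Lemma \ref{l:ndl} holds for $Y$ in these balls. With $E_i=B(z_i,\eta^2\ell/2)$, it gives
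$$
\langle Q^B_{4m\phi(\ell)}\1_{E_0},\1_{E_m}\rangle\ge cV(x,r).
$$
By Lemma \ref{l:an}, such a bound also holds at some time $u\in[s/4,s/2]$. Write $Q_s^B=Q_v^BQ_u^BQ_v^B$ and use Lemma \ref{l:ndl} in $B(x,\ell)$ and $B(y,\ell)$. We obtain $p^{\kappa,B}(s,x,y)\ge c/V(x,r)$.

In general, let $k\ge0$ be the least integer with $\delta(x)>2^{-k}r$. Choose $a=a(L)$ so that the times $s_j=a\phi(2^{-j}r)$, $j\ge0$, have sum at most $s/3$. Require $Y$ to move from $x$ to $W(x,2^{-j}r)$, successively for $j=k,k-1,\dots,0$, using time $s_j$ for the $j$-th move. By the first part, with a larger $L$, each move has probability at least $c_1$ and stays in a ball $B(x,cr)$. The total probability is at least $c_1^{k+1}\ge cw_r(x)^\nu$ for some $\nu$. Do the same from $y$, and use symmetry. Finally, connect $W(x,r)$ to $W(y,r)$ by the first part, in the remaining time, which lies in $[s/3,s]$. \qed

\begin{lemma}\label{l:onejump}
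For $L\ge1$ there are $C,\nu>0$ such that $w_r^\nu K_rw_r^\nu\le CQ_s$ whenever $s\sim_Lr$.
\end{lemma}

\pf Take $\nu$ and $L_2$ from Lemma \ref{l:crude} for $3L$, and let $B=B(x,L_2r)$. If $d(x,y)\ge(L_2+2)r$, the strong Markov property at $\tau_B$ and the L\'evy system formula give
\begin{align*}
p^\kappa(s,x,y)&\ge\int_{s/3}^{2s/3}\!\!\int_{B(x,r)}\int_{B(y,r)}p^{\kappa,B}(u,x,z)J(z,z')p^\kappa(s-u,z',y)\,dz'\,dz\,du\\
&\ge cs\,w_r(x)^\nu\,(A_rw_r^\nu J_rw_r^\nu A_r)(x,y)\,w_r(y)^\nu .
\end{align*}
Now use Lemma \ref{l:weight}. If $d(x,y)<(L_2+2)r$, use $K_r(x,y)\le c/V(x,r)$ and Lemma \ref{l:crude} with a larger $L$, and increase $\nu$. \qed

\begin{prop}\label{p:int}
There are $C_4,C_5,\nu_0>0$ such that, for all $t>0$,
$$
w_{\rho(t)}^{\nu_0}\,P_t\,w_{\rho(t)}^{\nu_0}\le C_4\,Q_{C_5t}.
$$
\end{prop}

\pf For $n\ge1$ let $r=\rho(t/n)$ and $s=t/(2n+1)$. Then $s\sim_L5r$ with $L$ independent of $n$ and $t$. Let $\nu_0$ be the exponent in Lemma \ref{l:onejump} for this $L$, and write $w=w_r^{\nu_0}$. Since $w_r\le5w_{5r}$, we have $wK_{5r}w\le cQ_s$. Moreover,
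$$
K_r\le cA_rw^2K_{5r}w^2A_r .
$$
On $\{d\ge3r\}$ this follows from Lemma \ref{l:weight} and Proposition \ref{p:basic}(iii). On $\{d<3r\}$ it holds because the right side is at least $c/V(x,r)$, by Lemma \ref{l:geo}(a). Both $A_r$ and $A_r^2$ are at most $cK_{5r}$. Hence
$$
wK_r^nw\le c^n(wK_{5r}w)^{2n+1}\le c_1^nQ_t .
$$
Since $w_{\rho(t)}\le w_r$, summing over $n$ gives $w_{\rho(t)}^{\nu_0}q_\theta(t)w_{\rho(t)}^{\nu_0}\le Q_t$ for $\theta\le1/(2c_1)$. Use this at time $C_2t$, and apply Theorem \ref{t:main}. \qed

\section{Proof of Theorems \ref{t:killed} and \ref{t:factor}}\label{s:bdry}

Fix $L\ge1$, $x\in D$ and $s\sim_Lr$. Constants in this section may depend on $L$. We write
$$
\tau=\tau_{B(x,r)},\qquad \xi=\tau\wedge s,\qquad \Omega_rg(x)=\E_xg(Y_\tau)=\int g\,d\omega_r^x .
$$
The first lemma says that surviving until $\xi$ is not much more likely than reaching the interior.

\begin{lemma}\label{l:box}
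There are $C$ and $L'$, independent of $x$, $r$ and $s$, such that
$$
\P_x\big(Y_\xi\in B(x,3r)\big)\le C\min\big\{Q_{2s}\1_{W(x,r)}(x),\ \Omega_r\1_{B(x,L'r)}(x)\big\}.
$$
\end{lemma}

\pf Denote the minimum by $\Theta$. For $0<\ell\le r$ let
$$
\pi(\ell)=\P_x\big(Y_u\in D_\ell\cap B(x,4r)\text{ for some }u\le\xi\big).
$$

\emph{Step 1.} We show that, for suitable $\nu$ and $L'$,
\begin{equation}\label{e:pi}
\pi(\ell)\le c\,(r/\ell)^\nu\,\Theta .
\end{equation}
Let $\sigma$ be the entrance time of $Y$ into $D_\ell\cap B(x,4r)$. On the event defining $\pi(\ell)$ we have $\sigma\le\xi$, $\delta(Y_\sigma)\ge\ell$ and $d(x,Y_\sigma)\le4r$. By Lemma \ref{l:crude}, given these three facts, $Y_{2s}\in W(x,r)$ with conditional probability at least $c(\ell/r)^\nu$. Next choose $x'$ with $d(x,x')=2r$. With conditional probability at least $c(\ell/r)^\nu$, the process goes from $Y_\sigma$ to $W(x',r)$ without leaving $B(x,L'r)$. In that case $Y_\tau\in B(x,L'r)$, since $W(x',r)$ is disjoint from $B(x,r)$. This proves \eqref{e:pi}.

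\emph{Step 2.} Call a \emph{stage of size $\ell$} a piece of the path of $X$ that ends when it has lasted time $\phi(\ell)$ or has left the ball of radius $\ell$ around its starting point. There are $c_0,\eps_1\in(0,1)$ such that, from any starting point $z\in M$, a stage of size $\ell$ visits $D_{\eps_1\ell}$ with probability at least $c_0$. To see this, apply Lemma \ref{l:ndl} with $5\phi(R)=\phi(\ell)$, $v=4\phi(R)$ and $f=\1_{W(z,\eta^2R)}$.

Let $\ell_i=a2^{-i}r$ for $i\ge1$, where $a=a(L)$ is so small that
\begin{equation}\label{e:small}
\sum_i(2i^2+1)\ell_i<r,\qquad \sum_ii^2\phi(\ell_i)<s .
\end{equation}
Define
$$
\sigma_i=\inf\{u\ge0: X_u\in D_{\eps_1\ell_i}\ \text{ or }\ d(X_{u-},X_u)\ge\ell_i\}.
$$
Then $\sigma_{i+1}\le\sigma_i$, and $\sigma_i=0$ for large $i$. Let $E_i=\{\sigma_i\le\xi,\ Y_{\sigma_i}\in B(x,3r)\}$. Let $F_i$ be the event that, for some $u\in[\sigma_{i+1},\sigma_i)$,
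$$
u-\sigma_{i+1}\ge i^2\phi(\ell_i)\qquad\text{or}\qquad d(X_u,X_{\sigma_{i+1}})\ge2i^2\ell_i .
$$
Cut the path after $\sigma_{i+1}$ into stages of size $\ell_i$. A stage completed before $\sigma_i$ moves less than $2\ell_i$ and avoids $D_{\eps_1\ell_i}$. On $F_i$ the first $i^2$ stages are of this kind. By the strong Markov property,
\begin{equation}\label{e:Fi}
\P_x(E_{i+1}\cap F_i)\le(1-c_0)^{i^2}\,\P_x(E_{i+1}).
\end{equation}

We claim that
\begin{equation}\label{e:incl}
\{Y_\xi\in B(x,3r)\}\subset E_1\cup\bigcup_{i\ge1}(E_{i+1}\cap F_i).
\end{equation}
On the left side, $E_i$ occurs exactly when $\sigma_i\le\xi$. If $E_1$ fails, choose $k$ with $\sigma_{k+1}\le\xi<\sigma_k$. Then $E_{i+1}$ occurs for all $i\ge k$. The intervals $[\sigma_{i+1},\sigma_i)$, $i\ge k$, cover $[0,\xi]$. If such an interval is non-empty, any jump at its left endpoint is shorter than $\ell_i$. So if no $F_i$ with $i\ge k$ occurred, \eqref{e:small} would give $\xi<s$ and $d(x,X_\xi)<r$. This contradicts the definition of $\xi$, and \eqref{e:incl} follows.

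\emph{Step 3.} We show that $\P_x(E_i)\le c^i\Theta$. On $E_i$, either $\delta(Y_{\sigma_i})\ge\eps_1\ell_i$, or $Y$ makes a jump of length at least $\ell_i$ into $B(x,3r)$ by time $\xi$. The first case has probability at most $\pi(\eps_1\ell_i/2)\le c^i\Theta$. Put $\ell=\ell_i/2$ and $O_j=D_{2^{-j}\ell}\cap B(x,4r)$. By Lemma \ref{l:weight} with $N=\nu+1$, the second case has probability at most
\begin{align*}
\E_x\int_0^\xi J_{2\ell}\1_{B(x,3r)}(Y_u)\,du&\le c\,\E_x\int_0^\xi J_\ell\big(w_\ell^{\nu+1}\1_{B(x,4r)}\big)(Y_u)\,du\\
&\le c\sum_{j\ge0}2^{-j(\nu+1)}\,\E_x\int_0^\xi J_\ell\1_{O_j}(Y_u)\,du .
\end{align*}
The last expectation is the mean number of jumps of length at least $\ell$ into $O_j$ by time $\xi$. There is such a jump with probability at most $\pi(2^{-j}\ell)$. After the first one, the mean number of further ones is at most $cs/\phi(\ell)$, since $J_\ell1\le c/\phi(\ell)$. By \eqref{e:pi}, the sum is therefore at most
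$$
c\,\big(1+s/\phi(\ell)\big)(r/\ell)^\nu\,\Theta\le c^i\Theta .
$$
The lemma now follows from \eqref{e:Fi} and \eqref{e:incl}, because $\sum_ic^{i}(1-c_0)^{i^2}<\infty$. \qed

\begin{lemma}\label{l:oneside}
For every $N\ge0$ there is $C$, independent of $x$, $r$, $s$ and $g$, such that
\begin{align}
Q_{2s}g(x)&\le C\,\Omega_rP_{6s}g(x),\label{e:U}\\
\Omega_rP_sg(x)&\le C\,Q_{2s}\big(w_r^NP_{6s}g\big)(x).\label{e:L}
\end{align}
\end{lemma}

\pf By the strong Markov property and \eqref{e:mono}, $Q_{2s}g(x)\le C_H\E_x[P_{2s}g(Y_\xi)]$. The event $\{\tau\le s\}$ contributes at most $\Omega_rP_{2s}g(x)$ to this expectation. By Lemma \ref{l:box} and Proposition \ref{p:basic}(ii), the event $\{\tau>s\}$ contributes at most
$$
c\,\Omega_r\1_{B(x,L'r)}(x)\sup_{B(x,r)}P_{2s}g\le c\,\Omega_rP_{6s}g(x).
$$
With \eqref{e:mono}, this proves \eqref{e:U}.

For \eqref{e:L}, write $\Omega_rP_sg(x)=I_1+I_2$, where $I_1$ is the contribution of $\{Y_\xi\in B(x,3r)\}$. From any point of $B(x,r)$, the process $X$ is in $B(x',r)$ at time $s$ with probability at least $c$, where $d(x,x')=2r$. So $\sup_z\E_z\tau\le cs$. By the L\'evy system formula and Proposition \ref{p:basic}, for $z\in B(x,3r)$,
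\begin{align*}
\E_z[P_sg(X_\tau)]&\le\sup_{B(x,3r)}P_sg+cs\mathop{\rm ess\,sup}_{B(x,r)}J_rP_sg\\
&\le c\sup_{B(x,3r)}P_{2s}g\le c\inf_{B(x,r)}P_{6s}g .
\end{align*}
The strong Markov property at $\xi$ and Lemma \ref{l:box} now give
$$
I_1\le c\,Q_{2s}\1_{W(x,r)}(x)\inf_{B(x,r)}P_{6s}g\le c\,Q_{2s}(w_r^NP_{6s}g)(x).
$$

The remaining part is $I_2=\E_x[g'(Y_\tau);\tau\le s]$, where $g'=\1_{B(x,3r)^c}P_sg$. Let $\nu$ be the exponent in Lemma \ref{l:crude} for $2L$, and put $\psi=w_r^\nu A_rg'$. This function vanishes on $B(x,2r)$. By the L\'evy system formula and Lemma \ref{l:weight},
$$
I_2=\E_x\int_0^\xi J_{2r}g'(Y_u)\,du\le c\,\E_x\int_0^\xi J_r\psi(Y_u)\,du=c\,\E_x[\psi(Y_\tau);\tau\le s].
$$
For $z\in D$ and $v\in[s,2s]$, Proposition \ref{p:basic}(ii) and Lemma \ref{l:crude} give
$$
\psi(z)\le c\,w_r(z)^\nu\inf_{B(z,r)}P_{6s}g\le c\,Q_v\big(\1_{W(z,r)}P_{6s}g\big)(z)\le c\,Q_v(w_r^NP_{6s}g)(z).
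$$
Take $z=Y_\tau$ and $v=2s-\tau$, and use the strong Markov property. This gives $I_2\le cQ_{2s}(w_r^NP_{6s}g)(x)$. \qed

\noindent{\bf Proof of Theorem \ref{t:killed}.}
For each fixed $x$, \eqref{e:U} and \eqref{e:L} are a.e. inequalities between densities. Use \eqref{e:U} at $x$ and at $y$, with $s=t/4$ and $r=\rho(3t)$. Then
$$
p^\kappa(t,x,y)=\int p^\kappa(2s,x,z)\,p^\kappa(2s,y,z)\,dz\le c\,\Pi(3t,x,y).
$$
Next use \eqref{e:L} at $x$ and at $y$, with $s=t/2$, $r=\rho(t)$ and $N=\nu_0$. By Proposition \ref{p:int} at time $6t$,
$$
\Pi(t,x,y)\le c\,\big(Q_tw_r^{\nu_0}P_{6t}w_r^{\nu_0}Q_t\big)(x,y)\le c\,p^\kappa\big((2+6C_5)t,x,y\big).
$$
So $p^\kappa\approx\Pi$, and integration in $t$ gives the estimate of $G$. Finally, Lemma \ref{l:oneside} with $g=1$ and $N=0$ shows that $\P_x(\zeta>2s)\asymp\omega^x_r(D)$ whenever $s\sim_Lr$. This gives the last assertion. \qed

\noindent{\bf Proof of Theorem \ref{t:factor}.}
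Let $r=\rho(t)$, $s=t/2$ and $h(x)=\omega_r^x(D)$. Condition \textbf{(F)} at radius $2r$ says that $J_{4r}w_{2r}^N\le c\,b_{2r}A_{2r}J_{2r}$. By Lemma \ref{l:weight} and Proposition \ref{p:basic}(i),
$$
J_{8r}\le cJ_{4r}w_{2r}^NA_{4r}\le c\,(J_{2r}1)\,A_{2r}K_{2r}A_{4r}\le c\,(J_{2r}1)\,P_s .
$$
A jump of length at least $2r$ from $B(x,r)$ leaves that ball. Hence $\E_x\int_0^\tau J_{2r}1(Y_u)\,du\le h(x)$. Splitting according to whether $Y_\tau\in B(x,9r)$, we get
\begin{equation}\label{e:fac}
\begin{split}
\Omega_rP_sg(x)&\le h(x)\sup_{B(x,9r)}P_sg+\E_x\int_0^\tau J_{8r}P_sg(Y_u)\,du\\
&\le c\,h(x)\sup_{B(x,9r)}P_{2s}g\le c\,h(x)P_{6s}g(x).
\end{split}
\end{equation}
Using this at $x$ and at $y$ gives $\Pi(t,x,y)\le ch(x)h(y)p(6t,x,y)$.

Now take $g=\1_{B(x,ar)^c}$ in \eqref{e:fac}. Outside $B(x,(a+1)r)$ we have $P_sg\ge cA_rg=c$. By \eqref{e:tail}, $P_{6s}g(x)\le cs/\phi(ar)$. So for a large fixed $a$,
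$$
\omega_r^x\big(B(x,(a+1)r)\big)\ge h(x)/2 .
$$
Proposition \ref{p:basic}(ii), in each variable, gives $\Pi(t,x,y)\ge ch(x)h(y)p(t/9,x,y)$. The result follows from Theorems \ref{t:killed} and \ref{t:main}. \qed

\section{Degenerate jump kernels and examples}\label{s:ex}

\noindent{\bf Proof of Proposition \ref{p:euclid}.}
(a) The proof of Lemma \ref{l:geo}(a) shows that $V(x,r)\asymp r^d$. Write $\EE_B(f)=\iint_{B\times B}(f(z)-f(z'))^2J(z,z')\,dz\,dz'$. By \cite[Theorem 1.20 and Remark 1.7]{CKW}, for $\alpha<2$ the condition PHI$^+(r^\alpha)$ follows from $J\le c|x-y|^{-d-\alpha}$, \textbf{(UJS)}, and the Poincar\'e inequality
\begin{equation}\label{e:PI}
\inf_{a\in\R}\int_{B(x_0,r)}(f-a)^2\le cr^\alpha\EE_{B(x_0,cr)}(f).
\end{equation}
By the same paper, the process is then conservative, and its heat kernel is H\"older continuous and satisfies the stable-like upper bound. So it has a Feller version satisfying \textbf{(A2)}. As in the proof of Theorem \ref{t:cons}(c), it remains only to prove \eqref{e:PI}. We use a standard chaining argument, cf.~\cite{Dy}; here $f$ may change sign.

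Let $f_\ell(x)$ be the mean of $f$ over $W(x,\ell)$. Suppose that $|x-x'|\le\ell$ and $\ell'\in\{\ell,\ell/2\}$. Cover $W(x,\ell)\cup W(x',\ell')$ by boundedly many balls of radius $a\ell$ centered in this set, and join their centers using Lemma \ref{l:geo}(c). If $a$ is small, then $J\ge c\ell^{-d-\alpha}$ on the product of the balls of radius $a\ell$ around any two equal or consecutive points of these chains. The triangle and Cauchy--Schwarz inequalities give
$$
|f_\ell(x)-f_{\ell'}(x')|^2\le c\,\ell^{\alpha-d}\EE_{B(x,c\ell)}(f).
$$
Integrate over $x\in B(x_0,r)$. In $L^2(B(x_0,r))$, for $\ell\le r$, we get
$$
\|f_\ell-f_{\ell/2}\|^2\le c\,\ell^\alpha\EE_{B(x_0,cr)}(f),\qquad \|f_r-f_r(x_0)\|^2\le c\,r^\alpha\EE_{B(x_0,cr)}(f).
$$
Since $f_\ell\to f$ a.e., summing over $\ell=2^{-j}r$ proves \eqref{e:PI}.

(b) In each variable, $\Phi$ is doubling and increasing up to a constant factor. Let $R=|x-y|\ge2r$, $u=1\wedge(\delta(x)/R)$, $v=1\wedge(\delta(y)/R)$ and $a=r/R$. On $W(x,r)$ we have $\delta\ge c(\delta(x)\vee r)$. Hence
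$$
A_rJ_r(x,y)\ge cR^{-d-\alpha}\Phi(u\vee a,v),
$$
which gives \textbf{(UJS)}. Integrating $J(x,\cdot)$ over $W(x',r)$, where $|x-x'|=2r$, gives $b_r(x)\ge c\,\Phi(w_r(x),1)$. If $u\ge a$, then $b_r(x)\ge c$, and \textbf{(F)} reduces to \textbf{(UJS)}. If $u<a$, let $v'=v\vee a$. Then $u/a=w_r(x)$ and $v/v'=w_r(y)$. Since $\log(1+v'/u)\le c\log(1+a/u)\log(1+v'/a)$,
$$
\Phi(u,v)\le c\,\Phi(u,v')\le c\,\Phi(u/a,1)\,\Phi(a,v')\le c\,b_r(x)\,w_r(y)^{-N}\Phi(a,v),
$$
where $N$ is a doubling exponent of $\Phi$. This is \textbf{(F)}. \qed

\begin{example}[No finite number of jumps suffices]
Let $D=\R^d_+$, $d\ge2$, and $\sB(x,y)=\1_{\{|x-y|\le x_d\wedge y_d\}}$. The set $\{z:\sB(z,y)=1\}$ is convex and lies between the closed balls of radii $y_d/2$ and $y_d$ around $y$. So \textbf{(UJS)} holds. If $J_{2r}(x,y)>0$, then $x_d\ge2r$ and $b_r(x)\ge c$. So \textbf{(F)} holds too. We claim that, for $x_d,y_d\le1$ and large $R=|x-y|$,
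$$
\exp(-c_1\log^2R)\le p(1,x,y)\le\exp(-c_2\log^2R).
$$

For the lower bound, connect unit balls near $x$ and $y$ by $n\asymp\log R$ steps through balls of radius at least $1$ and comparable to their height. Choose them so that consecutive balls are separated by at least $1$ and $\sB=1$ on their product. Each step has $k_{1/(9n)}$-mass at least $c/(nR^\alpha)$. Apply Theorem \ref{t:main} at time $1/9$, and then Proposition \ref{p:basic}(ii) in each variable.

For the upper bound, take $\theta$ small. By \eqref{e:Kn}, the terms of $q_\theta(C_2,x,y)$ with $n\ge\log^2R$ contribute at most $\exp(-\log^2R)$. Consider a chain $(z_i)$ with $n<\log^2R$ steps, and put $u_i=|z_i-x|+1+\rho(C_2)$. The step from $z_i$ has length at most $u_i$, so $u_{i+1}\le2u_i$. Hence, for each $j$ with $\sqrt R\le4^j\le R/4$, some step starts with $u_i\in[4^j,4^{j+1})$ and has length at least $4^j/n\ge R^{1/4}$. There are thus at least $m\ge c\log R$ such long steps. On $\{d\ge R^{1/4}\}$, the kernel $k_{C_2/n}$ and its integrals in either variable are at most $cR^{-\alpha/4}$. So $k^{(n)}_{C_2/n}(x,y)\le c^nR^{-m\alpha/4}$, and the claim follows.
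\end{example}

\begin{example}[Failure of the two-jump formula]
Let $D=\R^d_+$, $d\ge2$, and $\sB(x,y)=\Psi(x_d/|x-y|)\Psi(y_d/|x-y|)$. Here $\Psi=1$ on $[1,\infty)$ and $\Psi(e^{-s})=e^{-\psi(s)}$, where $\psi(0)=0$, $\psi'=\beta$ on $\bigcup_j[s_j,2s_j]$, $\psi'=0$ elsewhere, and $s_{j+1}/s_j\to\infty$. Condition \textbf{(UJS)} holds as in Proposition \ref{p:euclid}(b). The Matuszewska indices of $\Psi$ are $0$ and $\beta$, so the restriction in \cite{CKSV3} reads $\beta<\alpha$.

Let $x,y\in\partial D$, $|x-y|=1$, and let $t=r^\alpha$ be small. The two-jump expression of \cite{CKSV3} is comparable to $t\Psi(r)I(r)$, where
$$
I(r)=\int_r^{1/4}(r/u)^\alpha\,\Psi(r/u)\Psi(u)\,\frac{du}u .
$$
Consider three jumps: up to height $u$ above $x$, across to height $v$ above $y$, and down. Proposition \ref{p:basic}(i) and (ii) give $p(t,x,y)\ge ctI(r)^2$. At $r=e^{-2s_j}$, the range $u\asymp e^{-s_j}$ shows that
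$$
I(r)/\Psi(r)\ge\exp\big((\beta-\alpha-o(1))s_j\big).
$$
So the two-jump expression is not an upper bound when $\beta>\alpha$. Theorems \ref{t:main} and \ref{t:killed} apply for every $\beta$.
\end{example}

\begin{example}[The role of \textbf{(UJS)}]
On $\mathbb Z^3$, let $J^\eps=1$ between neighbors and $J^\eps=\eps$ between consecutive points $z_i=(iR,0,0)$, $0\le i\le n$, where $R\ge2$ and $\eps=R^{-5}$. Then $J^\eps\le J^{2\eps}\le2J^\eps$. Both kernels lie between $\1_{\{|x-y|=1\}}$ and $2|x-y|^{-5}$, and their second moments are bounded uniformly in $n$ and $R$.

Let $h(t)\sim ct^{-3/2}$ be the return probability of the nearest neighbor walk. Fix $n$ and $t$, and expand the heat kernel $p^\eps(t,z_0,z_n)$ in its perturbation series in $\eps$. Terms of order above $n$ sum to $O(\eps^{n+1})$. Among the others, those in which the nearest neighbor walk travels between distinct $z_i$ decay faster than any power of $R$. One term remains, so
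$$
\eps^{-n}p^\eps(t,z_0,z_n)\longrightarrow h^{*(n+1)}(t)\qquad(R\to\infty).
$$
Since $h$ is bounded, integrable and regularly varying, $h^{*(n+1)}(t)\sim(n+1)(\int h)^nh(t)$ as $t\to\infty$. Hence, for every $C\ge1$,
$$
\lim_{t\to\infty}\lim_{R\to\infty}\frac{p^{2\eps}(t,z_0,z_n)}{p^\eps(Ct,z_0,z_n)}=2^nC^{3/2}.
$$
As $n$ is arbitrary, no comparison as in Theorem \ref{t:cons}(a) holds with constants that depend only on an upper bound for the jump kernel and on coercivity.
\end{example}

\begin{thebibliography}{99}

\bibitem{Ar} D. G. Aronson, Bounds for the fundamental solution of a parabolic equation. \emph{Bull. Amer. Math. Soc.} 73 (1967).

\bibitem{BKKL} J. Bae, J. Kang, P. Kim and J. Lee, Heat kernel estimates for symmetric jump processes with mixed polynomial growths. \emph{Ann. Probab.} 47 (2019).

\bibitem{BB} M. T. Barlow and R. F. Bass, The construction of Brownian motion on the Sierpinski carpet. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 25 (1989).

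\bibitem{BBK} M. T. Barlow, R. F. Bass and T. Kumagai, Parabolic Harnack inequality and heat kernel estimates for random walks with long range jumps. \emph{Math. Z.} 261 (2009).

\bibitem{BGK} M. T. Barlow, A. Grigor'yan and T. Kumagai, On the equivalence of parabolic Harnack inequalities and heat kernel estimates. \emph{J. Math. Soc. Japan} 64 (2012).

\bibitem{BaBu} R. F. Bass and K. Burdzy, A probabilistic proof of the boundary Harnack principle. \emph{Seminar on Stochastic Processes, 1989}, Birkh\"auser, 1990.

\bibitem{CKK} Z.-Q. Chen, P. Kim and T. Kumagai, Global heat kernel estimates for symmetric jump processes. \emph{Trans. Amer. Math. Soc.} 363 (2011).

\bibitem{CK} Z.-Q. Chen and T. Kumagai, Heat kernel estimates for stable-like processes on $d$-sets. \emph{Stochastic Process. Appl.} 108 (2003).

\bibitem{CKW} Z.-Q. Chen, T. Kumagai and J. Wang, Stability of parabolic Harnack inequalities for symmetric non-local Dirichlet forms. \emph{J. Eur. Math. Soc.} 22 (2020); arXiv:1609.07594.

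\bibitem{CKW21} Z.-Q. Chen, T. Kumagai and J. Wang, Stability of heat kernel estimates for symmetric non-local Dirichlet forms. \emph{Mem. Amer. Math. Soc.} 271 (2021).

\bibitem{CKSV1} S. Cho, P. Kim, R. Song and Z. Vondra\v{c}ek, Heat kernel estimates for Dirichlet forms degenerate at the boundary. arXiv:2211.08606.

\bibitem{CKSV2} S. Cho, P. Kim, R. Song and Z. Vondra\v{c}ek, Markov processes with jump kernels decaying at the boundary. arXiv:2403.00480.

\bibitem{CKSV3} S. Cho, P. Kim, R. Song and Z. Vondra\v{c}ek, Heat kernel estimates for Markov processes in bounded sets with jump kernels decaying at the boundary. arXiv:2512.12991.

\bibitem{CKSV4} S. Cho, P. Kim, R. Song and Z. Vondra\v{c}ek, Dirichlet heat kernel estimates for Markov processes with jump kernels blowing up at the boundary. arXiv:2611.30172.

\bibitem{Do} Y. Domar, On the existence of a largest subharmonic minorant of a given function. \emph{Ark. Mat.} 3 (1957).

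\bibitem{Dy} B. Dyda, On comparability of integral forms. \emph{J. Math. Anal. Appl.} 318 (2006).

\bibitem{Gr} A. Grigor'yan, The heat equation on noncompact Riemannian manifolds. \emph{Mat. Sb.} 182 (1991).

\bibitem{KS} K. Kaleta and P. Sztonyk, Small time sharp bounds for kernels of convolution semigroups. \emph{J. Anal. Math.} 132 (2017); arXiv:1403.0912.

\bibitem{KSV1} P. Kim, R. Song and Z. Vondra\v{c}ek, On potential theory of Markov processes with jump kernels decaying at the boundary. \emph{Potential Anal.} 58 (2023); arXiv:1910.10961.

\bibitem{KSV2} P. Kim, R. Song and Z. Vondra\v{c}ek, Sharp two-sided Green function estimates for Dirichlet forms degenerate at the boundary. \emph{J. Eur. Math. Soc.} 26 (2024).

\bibitem{Mu} M. Murugan, A simplified characterization of stable-like heat kernel estimates. arXiv:2602.06388.

\bibitem{SC} L. Saloff-Coste, A note on Poincar\'e, Sobolev, and Harnack inequalities. \emph{Internat. Math. Res. Notices} (1992), no. 2.

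\end{thebibliography}
\end{document}
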